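# Alternating monodromy and strong approximation for Markoff surfaces at all large primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Meiri and Puder, and independently Cerbu, Gunther, Magee and Peilen, conjectured that the Markoff group acts as the alternating or symmetric group on the nonzero Markoff triples modulo $p$, taken up to sign changes. We prove this for every sufficiently large prime. More generally, we prove it for the large orbits of all the surfaces $x^2+y^2+z^2=xyz+\kappa$, $\kappa\ne4$, simultaneously. We deduce strong approximation for Markoff triples modulo every integer without small prime factors.

## 1. Introduction

Let $\Gamma$ be the group generated by the coordinate permutations and $(x,y,z)\mapsto(x,y,xy-z)$. Put
$$\rho_1(x,y,z)=(x,z,xz-y),\qquad \rho_2(x,y,z)=(z,y,yz-x),\qquad \Gamma^+=\langle\rho_1,\rho_2\rangle .$$
In the trace coordinates $(\operatorname{tr}A,\operatorname{tr}B,\operatorname{tr}AB)$, the group $\Gamma$ is the image of $\mathrm{Out}(F_2)=\mathrm{GL}_2(\mathbb Z)$, and its normal subgroup $\Gamma^+$ is the image of $\mathrm{SL}_2(\mathbb Z)$.

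For a prime $p$ and $\kappa\in\mathbb F_p$, let
$$X_\kappa=\{(x,y,z)\in\mathbb F_p^3: x^2+y^2+z^2=xyz+\kappa\}.$$
Let $Y_\kappa$ be the set of classes $[x,y,z]$ of these triples under changing the signs of two coordinates. Let $X^*(n)$ be the set of solutions of $x^2+y^2+z^2=xyz$ modulo $n$ that are nonzero modulo each prime factor of $n$. Let $Y^*(p)$ be the image of $X^*(p)$ in $Y_0$. For $p>3$ it has $p(p\pm3)/4$ elements, where $p\equiv\pm1 \pmod 4$.

**Conjecture** ([MP, Conjecture 1.2], [CGMP, Conjecture 1.3]). For $p\ge5$, the group $Q_p$ induced by $\Gamma$ on $Y^*(p)$ contains the alternating group.

### Previous results

* Bourgain, Gamburd and Sarnak [BGS], together with Chen [C1], proved that $\Gamma$ is transitive on $X^*(p)$ for all large $p$. Martin [M1] gave a short proof of Chen's step.
* Given transitivity, Meiri and Puder [MP] proved the conjecture for $p\equiv1\pmod 4$. For $p\equiv3\pmod4$ they need $(3+\sqrt5)/2$ to have order at least $32\sqrt{p+1}$. This holds for a density-one set of primes, by Carmon's appendix to [MP]. Their method was adapted to the largest orbit in [BBCL].
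* Meiri and Puder deduced transitivity on $X^*(n)$ for squarefree products of the primes they could treat. The lifting of transitivity from $p$ to $p^e$ is due to Bourgain, Gamburd and Sarnak; see Jang [J].
* For general $\kappa\neq4$, transitivity on the triples coming from generating pairs of $\mathrm{SL}_2(\mathbb F_p)$ was proved by Martin [M2] under a congruence condition on $p$. Chen [C2] recently proved it for all large $p$, using work of Kingsbury-Neuschotz [KN].

I know of no earlier determination of the permutation group for $\kappa\ne0$, although the $p$-cycle argument of [MP] is available when $\kappa-4$ is a nonzero square.

### New results

**Theorem A.** *There is an absolute constant $p_0$ such that the following hold for every prime $p>p_0$.*

1. *For each $\kappa\ne4$, the group $\Gamma^+$ has an orbit $O_\kappa\subseteq Y_\kappa$ containing all but $p^{5/3+o(1)}$ of the $p^2/4+O(p)$ points. This orbit is $\Gamma$-invariant.*
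2. *The image of $\Gamma^+$ in $\prod_{\kappa\ne4}\mathrm{Sym}(O_\kappa)$ contains $\prod_{\kappa\neq4}\mathrm{Alt}(O_\kappa)$.*

**Corollary B.** *Let $p$ be a sufficiently large prime.*

1. *$Q_p=\mathrm{Alt}(Y^*(p))$ if $p\equiv3\pmod{16}$, and $Q_p=\mathrm{Sym}(Y^*(p))$ otherwise.*
2. *The group induced by $\mathrm{Aut}(F_2)$ on $\{N\trianglelefteq F_2: F_2/N\cong \mathrm{PSL}_2(\mathbb F_p)\}$ contains the product of the alternating groups of all its orbits (the $T_2$-systems).*

*Proof.* By [BGS, C1], $O_0=Y^*(p)$. By [CGMP, Theorem 1.2], $Q_p$ consists of even permutations exactly when $p\equiv 3\pmod{16}$. This gives (1).

By [C2, Corollary 1.4 and §1.3], generating pairs of $\mathrm{SL}_2(\mathbb F_p)$ have commutator trace $\kappa-2\ne2$. For each such $\kappa$, these pairs up to automorphisms form one orbit, which trace coordinates identify with all but $O(1)$ points of $X_\kappa$. Passing to $\mathrm{PSL}_2$ divides by the sign changes. So the $T_2$-systems are the $O_\kappa$, which gives (2). ∎

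**Theorem C.** *There is an absolute constant $p_1$ such that $\Gamma$ is transitive on $X^*(n)$ whenever all prime factors of $n$ exceed $p_1$. Hence every element of $X^*(n)$ lifts to a positive integer solution of $x^2+y^2+z^2=xyz$.*

I have not computed the constants, and the conjecture is not settled here for the finitely many remaining primes. Only Corollary B(2) depends on the preprints [C2, KN].

### Method

We follow the strategy by which Xia, Zhang, Zhang and Zhu [XZZZ] classified shuffle groups. An element with large fixed point ratio reduces the identification of the group to a transitivity property, which is then proved in coordinates adapted to one generator. Here a power of $\rho_1$ fixes about half the points, and the property needed is primitivity.

Meiri and Puder also go through primitivity. The idea of comparing Legendre symbols along $\rho_1$-cycles that meet the same block is theirs. The obstacle is that cycles on different conics are matched by a map $s\mapsto s^j$ with $j$ uncontrolled, so Weil's bound does not apply. The main new ingredient, Theorem 4, removes this obstacle.

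Throughout, $p$ is large, $k=\overline{\mathbb F}_p$, and $\chi$ is the Legendre symbol. All implied constants and $o(1)$ terms are uniform in $\kappa$. We use the standard bounds $\tau(n)=n^{o(1)}$ and $\varphi(n)=n^{1-o(1)}$.

## 2. Conics and the large orbit

For $\varepsilon=\pm1$ put
$$m_\varepsilon=\frac{p-\varepsilon}{2},\qquad T_\varepsilon=\{t\in k:t^{p-\varepsilon}=1\},\qquad H_\varepsilon=\{t^2:t\in T_\varepsilon\}.$$
Thus $H_\varepsilon$ is cyclic of order $m_\varepsilon$. Put $m_0=p$. The numbers $m_1,m_{-1},m_0$ are pairwise coprime.

Call a Laurent polynomial $R=\sum R_it^i$ over $k$ *$\varepsilon$-real* if $R_{\varepsilon i}=R_i^p$ for all $i$. It is then an $\mathbb F_p$-rational function on the torus whose group of rational points is $T_\varepsilon$. If its exponents lie in $[-d,d]$ and it is not a square in $k(t)$, Weil's theorem gives
$$\sum_{t\in T_\varepsilon}\chi(R(t))\ll d\sqrt p. \tag{W}$$

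The *type* of $x\in\mathbb F_p$ is $\chi(x^2-4)$. The map $\rho_1$ fixes $x$ and acts on $(y,z)$ by a matrix of trace $x$ and determinant $1$. Therefore, for $\varepsilon\in\{0,\pm1\}$,
$$\rho_1^{m_\varepsilon}\text{ fixes }[x,y,z]\text{ whenever }x\text{ has type }\varepsilon. \tag{1}$$
Exchanging $x$ and $y$ exchanges $\rho_1$ and $\rho_2$, so each statement about $\rho_1$ has a counterpart for $\rho_2$.

Fix $\kappa\ne4$. Let $x$ have type $\varepsilon=\pm1$, and write $x=\omega+\omega^{-1}$ with $\omega\in T_\varepsilon$. As in [BGS], the points of $X_\kappa$ above $x$ are given by
$$y=a+b,\qquad z=a\omega+b\omega^{-1},\qquad ab=\lambda:=\frac{x^2-\kappa}{x^2-4}.$$
Here $a,b\in\mathbb F_p$ if $\varepsilon=1$, while $a\in\mathbb F_{p^2}$ and $b=a^p$ if $\varepsilon=-1$. Note that $\lambda\ne1$.

The map $\rho_1$ sends $(a,b)$ to $(a\omega,b\omega^{-1})$. Hence the second coordinate $y_i$ of $\rho_1^i(x,y,z)$ satisfies
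$$y_i^2-4=f(\theta^i),\qquad \theta=\omega^2,\qquad f(s)=a^2s+(2\lambda-4)+b^2s^{-1}. \tag{2}$$
This $f$ is $\varepsilon$-real, with discriminant $16(1-\lambda)\neq0$.

Call $x$ *nondegenerate* if $x^2\notin\{0,4,\kappa\}$. Only $O(p)$ points have degenerate first coordinate. For nondegenerate $x$, the function $f$ has two distinct zeros in $k^*$. The conic $\mathcal C(x)\subset Y_\kappa$, consisting of the classes with first coordinate $\pm x$, is a torsor under $T_\varepsilon/\{\pm1\}\cong H_\varepsilon$, and $\rho_1$ acts on it as $\theta$. Consequently $|Y_\kappa|=p^2/4+O(p)$, and each of the types $\pm1$ of the first coordinate accounts for $p^2/8+O(p)$ points.

The *order* of a nondegenerate $x$ is the order of $\theta$. There are $O(d)$ values of order $d$. Call $x$ *long* if it is nondegenerate of order $m_\varepsilon$. In that case $\mathcal C(x)$ is a single $\rho_1$-cycle. There are $\varphi(m_\varepsilon)-O(1)=p^{1-o(1)}$ long values of each type.

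**Lemma 1.** *For $S,S'\subseteq\mathbb F_p\setminus\{\pm2\}$, the number of points of $X_\kappa$ with $x\in S$ and $y\in S'$ differs from $|S||S'|$ by at most $2\sqrt{p|S||S'|}$.*

*Proof.* Put $c=4(\kappa-4)\neq0$. Given $x,y$, there are $1+\chi((x^2-4)(y^2-4)+c)$ choices of $z$. Evaluating the complete quadratic character sums gives
$$\sum_{A\in\mathbb F_p}\Big(\sum_{y\in S'}\chi(A(y^2-4)+c)\Big)^2=p\,\#\{(y,y')\in S'^2:y^2=y'^2\}-\Big(\sum_{y\in S'}\chi(y^2-4)\Big)^2\le2p|S'|.$$
Apply Cauchy–Schwarz, noting that $x\mapsto x^2-4$ is at most two-to-one. ∎

The next lemma is a version of the "endgame" of [BGS].

**Lemma 2.** *Theorem A(1) holds, and $O_\kappa$ contains every point whose first or second coordinate is long.*

*Proof.* Take a $\rho_1$-cycle in $\mathcal C(x)$, with $x$ nondegenerate of order $d\ge p^{2/3}$. Put $e=m_\varepsilon/d\le p^{1/3}$. The second coordinates on the cycle are the values $at+bt^{-1}$, where $t$ runs over the $e$-th powers in $T_\varepsilon$. We claim that at least $p^{3/5}$ of these values are long.

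The curve $E: at+bt^{-1}=w+w^{-1}$ is smooth, since $\lambda\ne1$. It has genus one, being a double cover of the $t$-line branched at the four zeros of $f(t^2)$. At its four points at infinity, $(\operatorname{ord}t,\operatorname{ord}w)$ takes the four values $(\pm1,\pm1)$.

It follows that $t$ and $w$ are independent modulo $\ell$-th powers in $k(E)^*$ for every prime $\ell$. Indeed, the orders leave only the possibility that $tw$ is a square, and its square root would be a function of degree one.

Thus, for $r\mid p-1$, the curve $at^e+bt^{-e}=w^r+w^{-r}$ is absolutely irreducible. It is a tame cover of $E$ of degree $er$, branched over at most four points, so it has genus $O(er)$. By Weil's theorem it has $p+O(er\sqrt p)$ points in $T_\varepsilon\times\mathbb F_p^*$.

Divide by $er$ and apply Möbius inversion over $r$. The number of points of $E$ with $t$ an $e$-th power in $T_\varepsilon$ and $w$ a primitive root is
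$$\frac pe\cdot\frac{\varphi(p-1)}{p-1}+O(p^{1/2+o(1)})\ge p^{2/3-o(1)}.$$
Each value $w+w^{-1}$ arises at most four times, and all but $O(1)$ of these values are long. This proves the claim.

Now take one such $\rho_1$-cycle and one such $\rho_2$-cycle. Let $S'$ be the set of long second coordinates on the former, and $S$ the set of long first coordinates on the latter. By Lemma 1, some point has $x\in S$ and $y\in S'$. Since long conics are single cycles, the two given cycles lie in the same $\Gamma^+$-orbit.

Hence all such cycles lie in one orbit $O_\kappa$. Its complement has size
$$\ll p+p\sum_{d\mid p^2-1,\ d<p^{2/3}}d\le p^{5/3+o(1)}.$$
Since $\Gamma$ permutes the $\Gamma^+$-orbits, it preserves $O_\kappa$. ∎

**Lemma 3.** *Let $M\subset Y_\kappa$ be the union of the $\rho_2$-cycles on which the type of the first coordinate is constant. Then $|M|\le p^{1+o(1)}$.*

*Proof.* By symmetry we may count the points of $\rho_1$-cycles on which the second coordinate has constant type. Let $x$ be nondegenerate of order $d$. By (2), the relevant cycles in $\mathcal C(x)$ correspond to the cosets of $\mu_d$ in $H_\varepsilon$ on which $\chi\circ f$ is constant. The constant $0$ accounts for at most two points.

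If $\chi\circ f$ is a nonzero constant on $s\mu_d$, then (W) applied to $f(st^{2m_\varepsilon/d})$ gives $d\ll\sqrt p$. Moreover, $f(\zeta t^2)f(\zeta't^2)$ can be a square only if $\zeta'=\pm\zeta$. So for such $d$, (W) gives
$$\sum_{s\in H_\varepsilon}\Big(\sum_{\zeta\in\mu_d}\chi(f(\zeta s))\Big)^2\ll dp+d^2\sqrt p\ll dp .$$
Each point of a coset with nonzero constant contributes $d^2$ to the left side. Thus $\mathcal C(x)$ contains $O(p/d)$ of the points being counted. Now sum over the $O(d)$ values of each order $d\mid p^2-1$, and add $O(p)$ for degenerate $x$. ∎

## 3. Rigidity of Legendre symbols under $s\mapsto s^j$

**Theorem 4.** *Fix $\varepsilon=\pm1$ and write $m=m_\varepsilon$, $H=H_\varepsilon$. Let*
$$f=As+B+Cs^{-1},\qquad g=A's+B'+C's^{-1}$$
*be $\varepsilon$-real, with $ABC(B^2-4AC)\ne0$ and $g$ nonconstant. Let $j$ be coprime to $m$. Suppose that*
$$\chi(f(s))=\chi(g(s^j))$$
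*for all but at most $p^{1/5}$ elements $s\in H$. Then $g(s)=cf(s)$ or $g(s)=cf(s^{-1})$ for some $c\in k^*$.*

A related question for Sidelnikov sequences was treated with Jacobi sums by Alaca and Millar [AM]. We instead play two recurrences for the Fourier coefficients against each other, in the spirit of Ore–Sato and Cobham-type theorems on compatible difference equations. We need a characteristic $p$ form of the classical nonvanishing of Casoratians.

**Lemma 5.** *Let $\gamma_1,\dots,\gamma_N\in k^*$, and let $P_1,\dots,P_N\in k[X]$ have degree less than $p$. Suppose that, for each $\gamma$, the $P_i$ with $\gamma_i=\gamma$ are linearly independent over $k$. Then*
$$\det\big(\gamma_i^rP_i(X+r)\big)_{0\le r<N,\ 1\le i\le N}\ne0.$$

*Proof.* Otherwise there is a nonzero polynomial $L(X,Z)=\sum_{r<N}c_r(X)Z^r$ with $\sum_rc_r(X)\gamma_i^rP_i(X+r)=0$ for all $i$. Let $D=\deg_XL$, and let $L_0(Z)$ be the coefficient of $X^D$.

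Fix $\gamma$, and let $e\geq 0$ be its multiplicity as a root of $L_0$. Write $L(X,\gamma(1+Z))=\sum_l s_l(X)Z^l$. Then $\deg s_l\le D$ for all $l$, and $\deg s_e=D$. So $w=\max_l(\deg s_l-l)$ is attained only at indices $l\le e$.

Let $\partial$ be the forward difference operator. Then $\sum_l s_l\partial^l$ kills every $P_i$ with $\gamma_i=\gamma$. If it kills a monic polynomial of degree $d$, the coefficient of $X^{d+w}$ gives
$$\sum_{l:\ \deg s_l-l=w}\operatorname{lead}(s_l)\,d(d-1)\cdots(d-l+1)=0.$$
The left side is a nonzero polynomial in $d$ of degree at most $e$. So at most $e$ degrees $d<p$ occur in the kernel, and at most $e$ indices have $\gamma_i=\gamma$. Summing over $\gamma$ gives $N\le\deg L_0<N$, a contradiction. ∎

*Proof of Theorem 4.* Replacing $(g(s),j)$ by $(g(s^{-1}),-j)$ if necessary, assume $C'\ne0$. Put $h=(p-1)/2$, and write $f^h=\sum_{|i|\le h}f_is^i$ and $g^h=\sum_{|i|\le h} g_is^i$.

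**Step 1: a recurrence.** If $2e\equiv-1\pmod p$, the Laurent series $\phi=f^e=\sum\phi_is^i$ satisfies $2f\phi'+f'\phi=0$. Equivalently,
$$A(i-\tfrac12)\phi_{i-1}+Bi\phi_i+C(i+\tfrac12)\phi_{i+1}=0. \tag{3}$$
Let $(U_r)_{r\ge0}$ and $(V_r)_{r\ge0}$ be the solutions in $k(X)$ of
$$A(X+r-\tfrac12)W_{r-1}+B(X+r)W_r+C(X+r+\tfrac12)W_{r+1}=0\qquad(r\ge1) \tag{4}$$
with $(U_0,U_1)=(1,0)$ and $(V_0,V_1)=(0,1)$. For $r<N$, they become polynomials of degree at most $N$ after multiplication by $\prod_{l=1}^{N-2}(X+l+\frac12)$.

We have $i+\frac12\ne0$ in $k$ for $-h\le i<h$. Hence (3) gives
$$f_{i+r}=U_r(i)f_i+V_r(i)f_{i+1}\qquad(-h\le i\le i+r\le h), \tag{5}$$
and no poles occur. Since $f_h=A^h\neq0$, it follows that
$$(f_i,f_{i+1})\ne(0,0)\qquad(-h\le i<h). \tag{6}$$
The analogue of (5) holds for $g$, because $C'\neq0$.

**Step 2: independence.** *Let $\delta$ run over at most ten distinct elements of $\mathbb F_p$, and let $\zeta$ run over finitely many distinct elements of $k^*$. Then the square matrix with rows $r=0,1,\dots$ and columns*
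$$(U_r(X+\delta))_r,\qquad(V_r(X+\delta))_r,\qquad(\zeta^r)_r$$
*is nonsingular over $k(X)$.*

To see this, write $sf=C(1-\alpha s)(1-\beta s)$, where $\alpha\ne\beta$ are nonzero. By partial fractions, the coefficient of $s^i$ in $f^{-(h+1)}$ is $\alpha^iP(i)+\beta^iQ(i)$ for all $i\ge0$. Here $P$ and $Q$ are polynomials of degree exactly $h$, because the two poles have order $h+1\le p$.

Substituting in (3) gives $\alpha^i\tilde P(i)+\beta^i\tilde Q(i)=0$ for $i\ge1$, where $\tilde P,\tilde Q$ have degree at most $h+1<p$. Comparing $i$ with $i+p$ and using $\alpha^p\ne\beta^p$, we get $\tilde P=\tilde Q=0$. This says that $(\alpha^rP(X+r))_r$ and $(\beta^rQ(X+r))_r$ solve (4). They are therefore $k(X)$-combinations of $(U_r)$ and $(V_r)$.

It now suffices to apply Lemma 5 to the pairs $(\alpha,P(X+\delta))$, $(\beta,Q(X+\delta))$ and $(\zeta,1)$. To check its hypothesis, suppose that $\sum_\delta c_\delta P(X+\delta)$ is constant. Taylor's formula gives $\sum_\delta c_\delta\delta^l=0$ for $0\le l<h$, so all $c_\delta$ vanish by Vandermonde's determinant. The same holds for $Q$.

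**Step 3: Fourier coefficients.** For $\Phi:H\to k$, put $\widehat\Phi(n)=m^{-1}\sum_{s\in H}\Phi(s)s^{-n}$. Regard $F=\chi\circ f=f^h$ and $G=\chi\circ g=g^h$ as $k$-valued functions on $H$. Since $m\in\{h,h+1\}$,
$$\widehat F(n)=f_n+f_{n-m},\qquad\widehat G(n)=g_n+g_{n-m}\qquad(0<n<m). \tag{7}$$
The function $G(s^j)-F(s)$ is supported on at most $p^{1/5}$ points. So there are a set $\mathcal E\subset H$ with $|\mathcal E|\le p^{1/5}$ and constants $w_\zeta$ such that
$$\widehat G(i)=\widehat F(ji)+\sum_{\zeta\in \mathcal E}w_\zeta\zeta^{ji}\qquad(i\in\mathbb Z). \tag{8}$$

By (7) and the analogue of (5), the five values $\widehat G(i),\dots,\widehat G(i+4)$ are combinations of $g_i,g_{i+1},g_{i-m},g_{i-m+1}$. The coefficients are fixed rational functions of $i$ of bounded degree. Five vectors in $k(X)^4$ are dependent. Hence there are polynomials $q_0,\dots,q_4$ of degree $O(1)$, not all zero, with
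$$\sum_{l=0}^4q_l(i)\,\widehat G(i+l)=0\qquad(0<i\le m-5). \tag{9}$$

Put $R_\zeta=\sum_l\zeta^{jl}q_l\in k[X]$, and set
$$I=\{l:q_l\ne0\},\qquad \mathcal E'=\{\zeta\in\mathcal E:R_\zeta\ne0\},\qquad N=4|I|+|\mathcal E'|.$$
Then $4\le N\le20+p^{1/5}$.

**Step 4: many lattice points lie on a curve.** Let $jj'\equiv1\pmod m$, and let $\langle\cdot\rangle$ denote the residue in $[0,m)$. For $0\le n<m$, put $n'=\langle j'n\rangle$. All but at most $10N$ values of $n$ satisfy
$$0<\langle n+jl\rangle\le m-N\quad(0\le l\le4),\qquad 0<\langle n'+j'r\rangle\le m-5\quad(0\le r<N). \tag{10}$$
Consider the offsets
$$\delta_l=\langle n+jl\rangle-n,\qquad J_r=\langle n'+j'r\rangle-n'.$$
Each $\delta_l$ is a step function of $n$ with at most one jump. Each $J_r$ is such a function of $n'$. Also $\delta_0=J_0=0$. So the list of all offsets takes at most $5N$ values. Fix a set $\mathcal N$ of $\gg m/N$ integers $n$ that satisfy (10) and share the same offsets.

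Let $n\in\mathcal N$ and $0\le r<N$. Apply (9) at $i=n'+J_r$, and note that $j(i+l)\equiv n+\delta_l+r \pmod m$. By (8) and (7),
$$\sum_{l\in I}q_l(n'+J_r)\sum_{\delta\in\{\delta_l,\ \delta_l-m\}}f_{n+\delta+r}+\sum_{\zeta\in\mathcal E'}R_\zeta(n'+J_r)\,\zeta^r\,w_\zeta\zeta^n=0. \tag{11}$$

Let $\mathcal M(X,X')$ be the $N\times N$ matrix with rows $0\le r<N$ and the following columns:
$$q_l(X'+J_r)\,U_r(X+\delta),\qquad q_l(X'+J_r)\,V_r(X+\delta),\qquad R_\zeta(X'+J_r)\,\zeta^r.$$
Here $l\in I$, $\delta\in\{\delta_l,\delta_l-m\}$ and $\zeta\in\mathcal E'$. By (5) and (11), $\mathcal M(n,n')$ kills the vector with entries $f_{n+\delta}$, $f_{n+\delta+1}$ and $w_\zeta\zeta^n$. This vector is nonzero by (6). Thus $\det\mathcal M(n,n')=0$ for all $n\in\mathcal N$.

On the other hand, $\det\mathcal M$ is not identically zero. The integers $n+\delta$ are distinct and lie in $[-h,h]$, so the $\delta$ are distinct modulo $p$. Take the leading coefficient in $X'$ of each column. This removes the offsets $J_r$ and leaves, up to nonzero column scalars, the nonsingular matrix of Step 2.

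Clear denominators in the at most twenty columns that involve $X$. We obtain a nonzero polynomial $\Delta(X,X')$ of total degree $O(N)$ that vanishes at $(n,n')$ for all $n\in\mathcal N$.

**Step 5: a short vector.** The points $(n,n')$ belong to the lattice
$$\Lambda=\{(u,v)\in\mathbb Z^2:u\equiv jv \!\!\pmod m\},$$
which has determinant $m$. Choose a reduced basis $e_1,e_2$, so that $|e_1|\le|e_2|$ and $|e_1||e_2|\le2m$. We claim that $|e_1|\ll N^2$. We may assume $|e_1|\ge10$.

By Cramer's rule, a lattice point $c_1e_1+c_2e_2\in[0,m)^2$ has $|c_1|,|c_2|\le3m/|e_1|$. The integers in this range are distinct modulo $p$. Since $p\nmid m$, the polynomial $\Delta(c_1e_1+c_2e_2)$ in $c_1,c_2$ is nonzero. By the Schwartz–Zippel bound it has $O(Nm/|e_1|)$ zeros in this box. Therefore $m/N\ll Nm/|e_1|$, as claimed.

Write $e_1=(u,v)$. Then $|u|,|v|\ll p^{2/5}$. Both are nonzero, because $j$ is a unit modulo $m$.

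**Step 6: Weil's bound.** Substituting $s=t^{2v}$ in the hypothesis gives
$$\sum_{t\in T_\varepsilon}\chi\big(f(t^{2v})g(t^{2u})\big)=p+O(p^{3/5}).$$
If $f(t^{2v})g(t^{2u})$ were not a square in $k(t)$, then (W) would bound this sum by $O(p^{9/10})$. So it is a square.

Let $\mathcal Z\subset k^*$ be the set of the $4|v|$ zeros of $f(t^{2v})$, all of which are simple. Then $\mathcal Z$ is also the set of zeros of odd order of $g(t^{2u})$ in $k^*$. Hence $|v|\le|u|$, and $\mathcal Z$ is stable under $\mu_{2|u|}$.

Since $B\ne0$, the two zeros of $f$ are not negatives of each other, so no scalar other than $1$ permutes them. The stabiliser of $\mathcal Z$ in $k^*$ is therefore $\mu_{2|v|}$, and so $u\mid v$. Thus $u=\pm v$, and $g(s^{\pm1})$ vanishes at both zeros of $f$. It is therefore a scalar multiple of $f$. ∎

## 4. Primitivity

**Proposition 6.** *Let $\kappa,\kappa'\ne4$. Let $\pi:O_\kappa\to Z$ and $\pi':O_{\kappa'}\to Z$ be surjective maps of $\Gamma^+$-sets, with $|Z|>1$. Then $\kappa=\kappa'$ and $\pi'$ is bijective.*

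*In particular, $\Gamma^+$ is primitive on each $O_\kappa$, and these actions are pairwise non-isomorphic.*

*Proof.* Let $M\subset Y_\kappa$ be the set in Lemma 3. We first show:

$(*)$ *If $w\in O_\kappa\setminus M$, and $w'$ has image $\pi(w)$ under $\pi$ or $\pi'$, then the second coordinates of $w$ and $w'$ have the same type.*

Suppose the types differ. By (1) and coprimality, $\rho_2$ fixes $\pi(w)$. So $\pi$ is constant on the $\rho_2$-cycle of $w$. Since $w\notin M$, two types of first coordinate occur on this cycle, so $\rho_1$ also fixes $\pi(w)$. As $Z$ is transitive, this contradicts $|Z|>1$.

**Choice of a point.** Call $x$ *good* if it is long, has $\lambda\ne2$, and satisfies $|\mathcal C(x)\cap M|\le p^{1/5}$. By Lemma 3, at most $p^{4/5+o(1)}$ long values fail to be good. So Lemma 1 gives $p^{2-o(1)}$ points with $x$ and $y$ both good. Choose one of them, $u=[x,y,z]\in O_\kappa$, with $x^2\ne y^2$.

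Let $v=[x',y',z']\in O_{\kappa'}$ satisfy $\pi'(v)=\pi(u)$. We show that $\kappa'=\kappa$ and $v=u$. This suffices, since all fibres of $\pi'$ have the same size.

**Comparing the cycles.** Let $x$ have type $\varepsilon$, put $m=m_\varepsilon$, and attach $f,\theta,\lambda$ to $u$ as in (2).

Suppose that $\rho_1^\ell$ fixes $\pi(u)$. By $(*)$, $\chi(f(s))=\chi(f(\theta^\ell s))$ for all but at most $p^{1/5}$ elements $s\in H_\varepsilon$. By (W), multiplication by $\theta^\ell$ permutes the zeros of $f$. Since $\lambda\ne2$, this forces $\theta^\ell=1$. So the $\rho_1$-cycle of $\pi(u)$ has length $m$.

The length of the $\rho_1$-cycle of $v$ is therefore a multiple of $m$. By (1), $x'$ has type $\varepsilon$. Attach $g,\theta',\lambda'$ to $v$ as in (2). Then $\theta'$ has order $m$, so $\theta'=\theta^j$ with $j$ coprime to $m$. Also $g$ is nonconstant, since $(y',z')\ne(0,0)$.

Applying $(*)$ to the pairs $(\rho_1^iu,\rho_1^iv)$ verifies the hypothesis of Theorem 4. Hence $g(s)=cf(s^{\pm1})$. Comparing coefficients and evaluating at $s=1$ gives
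$$\lambda'^2=c^2\lambda^2,\qquad\lambda'-2=c(\lambda-2),\qquad y'^2-4=c(y^2-4).$$
If $\lambda'=c\lambda$, then $c=1$. If $\lambda'=-c\lambda$, then $c=1/(1-\lambda)=1-\lambda'$.

**Conclusion.** Put
$$\xi=\frac{x^2-4}{\kappa-4}=\frac1{1-\lambda},\qquad\eta=\frac{y^2-4}{\kappa-4},\qquad r=\frac{\kappa'-4}{\kappa-4},$$
and define $\xi',\eta'$ in the same way from $v$ and $\kappa'$. Goodness gives $\xi,\eta\notin\{0,\pm1\}$, and we chose $\xi\ne\eta$. We have shown that one of the following holds:
$$\text{(I)}\ \ \xi'=\xi,\ \ r\eta'=\eta;\qquad\qquad\text{(II)}\ \ \xi'=1/\xi,\ \ r\eta'=\xi\eta.$$
Since $y$ is also good, symmetry gives one of
$$\text{(I}'\text{)}\ \ \eta'=\eta,\ \ r\xi'=\xi;\qquad\qquad\text{(II}'\text{)}\ \ \eta'=1/\eta,\ \ r\xi'=\xi\eta.$$

Three of the four combinations are impossible:

* (I) and (II′) give $\eta^2=r=\eta$.
* (II) and (I′) give $\xi^2=r=\xi$.
* (II) and (II′) give $\xi\eta^2=r=\xi^2\eta$.

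So (I) and (I′) hold. Thus $\kappa'=\kappa$, $x'^2=x^2$ and $y'^2=y^2$.

The alternative (I)/(II) used only the goodness of $x$, so it also applies to the pair $(\rho_1u,\rho_1v)$. Case (II) is excluded because $\xi'=\xi\ne\pm1$. Hence $z'^2=z^2$. The equation of the surface now gives $x'y'z'=xyz$, and so $v=u$. ∎

## 5. Fixed point ratios: proof of Theorem A(2)

The *fixed point ratio* of a permutation is the proportion of points that it fixes. We use the following consequence of the classification of finite simple groups.

**Theorem** (Burness–Guralnick [BG, Corollary 2]). *Suppose that a finite primitive group $G$ has an element of prime order $r$ with fixed point ratio greater than $1/\sqrt{r+1}$. Then $(A_N)^t\le G\le S_N\wr S_t$ in product action on $\Omega^t$, where $t\geq1$ and $\Omega$ is the set of $\ell$-subsets of $\{1,\dots,N\}$ for some $1\le\ell<N/2$.*

Let $G$ be the group induced by $\Gamma^+$ on $O_\kappa$. It is primitive by Proposition 6.

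For $\varepsilon=\pm1$, let $\sigma_\varepsilon\in G$ be induced by $\rho_1^{\,p\,m_{-\varepsilon}}$. By (1), it moves only points whose first coordinate has type $\varepsilon$. So $\sigma_1$ and $\sigma_{-1}$ have disjoint supports, and each has fixed point ratio at least $\frac12-o(1)$. Moreover, $\sigma_\varepsilon$ has order $m_\varepsilon$, and it acts as an $m_\varepsilon$-cycle on each long conic of type $\varepsilon$.

A power of $2$ and a power of $3$ differ by $1$ only if both are at most $9$. So one of the consecutive integers $m_1,m_{-1}$ has a prime factor $r\ge5$. A power of the corresponding $\sigma_\varepsilon$ has order $r$ and fixed point ratio at least $\frac12-o(1)>1/\sqrt6$. Hence $G$ has the form given in the theorem. We show that $\ell=t=1$.

An element outside $(S_N)^t$ has fixed point ratio at most $1/|\Omega|\le1/3$. So both $\sigma_1$ and $\sigma_{-1}$ lie in $(S_N)^t$. If they had nontrivial components in two different positions, some point would be moved by both. Thus each has exactly one nontrivial component $\tau_{\pm1}\in S_N$, and these are in the same position.

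Suppose that $\ell\ge2$. Choose $a$ moved by $\tau_1$ and $b$ moved by $\tau_{-1}$. Since $\ell\geq 2$ and $N-\ell\ge2$, some $\ell$-set contains exactly one point of each of the pairs $\{a,\tau_1a\}$ and $\{b,\tau_{-1}b\}$. Both permutations move this set, a contradiction.

So $\ell=1$. Then $\tau_1$ and $\tau_{-1}$ have disjoint cycles of lengths $m_1$ and $m_{-1}$, whence $N\ge p$. Since $N^t=|O_\kappa|<p^2$, we get $t=1$. Therefore $G\ge\mathrm{Alt}(O_\kappa)$.

Finally, let $D$ be the commutator subgroup of the image of $\Gamma^+$ in $\prod_\kappa\mathrm{Sym}(O_\kappa)$. It is a subdirect product of the nonabelian simple groups $\mathrm{Alt}(O_\kappa)$. If it is not the whole product, then its projection to some two factors is the graph of an isomorphism.

Since the degrees exceed $6$, that isomorphism is induced by a unique $D$-equivariant bijection $O_\kappa\to O_{\kappa'}$. By uniqueness and the normality of $D$, this bijection is $\Gamma^+$-equivariant. This contradicts Proposition 6. ∎

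## 6. Composite moduli: proof of Theorem C

For squarefree $n$, the theorem follows from Corollary B(1) and [MP, Theorem 1.6]. We prove the general case, starting from their argument with composition factors.

We use induction on the number of prime factors. Write $n=n'p^e$, where $p$ is the largest prime factor and $p\nmid n'$. Let $K\trianglelefteq\Gamma$ be the kernel of the action on $X^*(n')$. It suffices to show that $K$ is transitive on $X^*(p^e)$.

The integer $L=|\mathrm{SL}_2(\mathbb Z/n')|$ is prime to $p$, and $\rho_1^L,\rho_2^L\in K$. For a prime $q>3$, the surface is smooth modulo $q$ away from the origin. So for $i\ge1$ the fibres of $X^*(q^{i+1})\to X^*(q^i)$ are affine planes over $\mathbb F_q$, and $\Gamma$ acts by affine maps between them.

**Step 1: $K$ is transitive on $Y^*(p)$.** Let $q^d$ exactly divide $n'$. The group induced on $X^*(q^d)$ maps onto $Q_q$. The kernel has a normal series whose factors embed in powers of $S_4$ and of $\mathrm{AGL}_2(\mathbb F_q)$, so its order is prime to $p$.

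Hence every composition factor of $\Gamma/K$ of order divisible by $p$ is some $\mathrm{Alt}(Y^*(q))$ with $q\mid n'$. None of these is $\mathrm{Alt}(Y^*(p))$, because $p\nmid q(q\pm3)$. So the image of $K$ in $Q_p$ is a nontrivial normal subgroup, and it is therefore transitive.

**Step 2: $K$ is transitive on $X^*(p)$.** The group $\Gamma$ permutes the $K$-orbits, and each $K$-orbit maps onto $Y^*(p)$. So each contains a point fixed by $\rho_1^{p-1}$ and a point fixed by $\rho_1^{p+1}$. Thus $\rho_1^2$ preserves every $K$-orbit. The same holds for $\rho_2^2$.

Choose $\varepsilon$ with $m_\varepsilon$ even. By Lemma 1, choose a class whose first two coordinates are long of type $\varepsilon$. For such coordinates $\omega^{m_\varepsilon}=-1$. So on the four lifts of this class, $\rho_1^{m_\varepsilon}$ and $\rho_2^{m_\varepsilon}$ act as the sign changes $(x,-y,-z)$ and $(-x,y,-z)$. The four lifts therefore lie in one $K$-orbit. Every $K$-orbit contains one of them, so there is only one orbit.

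**Step 3: local shears.** By Lemma 1, choose $u_0\in X^*(p)$ with its first two coordinates of type $1$ and with $2z\ne xy$. By Hensel's lemma, its lifts to $\mathbb Z_p$ are parametrised by their coordinates $(x,y)$.

On these lifts, write $x=\omega+\omega^{-1}$ with $\omega\in\mathbb Z_p^*$ in a fixed residue class, and put $\omega^{p-1}=1+p\xi$. Define $\eta$ from $y$ in the same way. Then $(\xi,\eta)\bmod p$ are affine coordinates on the fibre of $X^*(p^2)$ over $u_0$.

Write $y=a+b$ and $z=a\omega+b\omega^{-1}$. The element $a-b$ is a unit, since $2z-xy=(a-b)(\omega-\omega^{-1})$. For $i\ge1$, the element $\rho_1^{L(p-1)p^{i-1}}\in K$ fixes $x$ and acts by
$$y\longmapsto y+Lp^i\xi\,(a-b)\pmod{p^{i+1}}. \tag{12}$$
There is a symmetric formula for $\rho_2$.

**Step 4: $K$ is transitive on $X^*(p^2)$.** For $i=1$, the two maps act on the fibre over $u_0$ as
$$(\xi,\eta)\mapsto(\xi,\eta+c\xi),\qquad(\xi,\eta)\mapsto(\xi+c'\eta,\eta),\qquad cc'\ne0.$$
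They generate $\mathrm{SL}_2(\mathbb F_p)$. So if $K$ is intransitive on $X^*(p^2)$, it has exactly two orbits, and the smaller one, $W$, maps bijectively onto $X^*(p)$. Since $K$ is normal, $W$ is $\Gamma$-invariant. We rule this out.

Suppose that $p\equiv1\pmod4$. Then some $w\in W$ has $x\equiv2$, and hence $(y-z)^2\equiv-4\pmod p$. The matrix of $\rho_1$ on $(y,z)$ is $1+S$ with $S^2\equiv0\pmod p$. Its $p$-th power is $1+pS$ modulo $p^2$. Since $S(y,z)\equiv(z-y,z-y)\not\equiv0 \pmod p$, the points $w$ and $\rho_1^pw$ are distinct points of $W$ with the same reduction. This is a contradiction.

Suppose that $p\equiv3\pmod4$. Then all coordinates are units, and we use Martin's summation argument [M1] modulo $p^2$. The involution $x\mapsto yz-x$ of $W$ shows that $2\sum_W x/(yz)=|W|$ in $\mathbb Z/p^2$. The same holds for the other two coordinates. Since
$$\frac{x}{yz}+\frac y{xz}+\frac z{xy}=1,$$
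we get $2|W|\equiv3|W|\pmod{p^2}$. This contradicts $|W|=p(p-3)$.

**Step 5: higher powers.** Suppose that $K$ is transitive on $X^*(p^i)$ for some $i\ge2$. Choose a point of $X^*(p^i)$ above $u_0$ at which $\xi$ and $\eta$ are units. On its fibre in $X^*(p^{i+1})$, the map (12) and its counterpart are nonzero translations in the $y$ and $x$ directions. They act transitively on this fibre, so $K$ is transitive on $X^*(p^{i+1})$.

This proves that $\Gamma$ is transitive on $X^*(n)$. The last assertion of Theorem C follows because the $\Gamma$-orbit of $(3,3,3)$ consists of positive integer solutions. ∎
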